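# A sharp power saving for nonlinear corners in finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P,Q$ be rational functions such that $1,P,Q$ are linearly independent. We prove the counting formula for the corners $(x,y),(x+P(t),y),(x,y+Q(t))$ in $\mathbb F_q^2$ with error $O(q^{-1/4})$, provided the characteristic is large in terms of the degrees. The best previous exponents were $1/40960$ for rational functions and $1/8$ for polynomials. The exponent $1/4$ is best possible when $q=p^2$. Over prime fields we show that it cannot be raised beyond $1/3$. We deduce that every set of density at least $Cq^{-1/6}$ contains a corner. The previous density exponents were $1/122880$ for rational functions and $1/14$ for polynomials.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$, and let $P,Q\in k(t)$. The degree of a rational function in lowest terms is the larger of the degrees of its numerator and denominator. For $f_0,f_1,f_2:k^2\to\mathbb C$ put

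$$\Lambda(f_0,f_1,f_2)=\frac1{q^3}\sum_{x,y,t\in k}f_0(x,y)\,f_1(x+P(t),y)\,f_2(x,y+Q(t)),$$

where poles of $P$ and $Q$ are omitted. Writing $\mathbb E$ for the uniform average, the expected value of $\Lambda$ is

$$\mathcal M(f_0,f_1,f_2)=\mathbb E_{x,y}\Big[f_0(x,y)\ \mathbb E_a f_1(a,y)\ \mathbb E_b f_2(x,b)\Big].$$

### Previous results

The table lists the best results we know of. All assume that $1,P,Q$ are linearly independent, and the earlier ones are stated for $q=p$.

| Source | Class of $P,Q$ | $\Lambda-\mathcal M$ for $1$-bounded $f_i$ | Density forcing a corner |
|---|---|---|---|
| Han–Lacey–Yang [HLY] | polynomials of distinct degrees, or both quadratic | $p^{-1/8}$ | $p^{-1/16}$ |
| Kuca [Ku] | polynomials | $p^{-c}$, $c$ depending on $P,Q$ | $p^{-c}$ |
| Lim [Li] | rational functions | $p^{-1/40960}$ | $p^{-1/122880}$ |
| Li–Shen–Truong–Wu [LSTW] | polynomials | $p^{-1/8}$ | $p^{-1/14}$ |
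| **This paper** | rational functions | $q^{-1/4}$ | $q^{-1/6}$ |

The corner problem contains the problem of counting progressions $x,x+P(t),x+Q(t)$, studied by Bourgain–Chang [BC] and Peluse [Pe]. There the best error exponents were $1/8$ for polynomials (Dong–Li–Sawin [DLS]) and $1/10$ for rational functions (Hong–Lim [HL]). For the particular progression $x,x+t,x+t^2$, Kavrut–Wu [KW] obtained $3/16$ and Lewko [Le] obtained $1/4$.

### New results

Let $\|f\|_2=(\mathbb E|f|^2)^{1/2}$. As in [LSTW], we use the mixed norms

$$\|f\|_{\rm row}^4=\mathbb E_y\big(\mathbb E_x|f(x,y)|^2\big)^2,\qquad \|f\|_{\rm col}^4=\mathbb E_x\big(\mathbb E_y|f(x,y)|^2\big)^2 .$$

Both norms lie between $\|f\|_2$ and $\|f\|_\infty$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $P,Q\in k(t)$ have degree at most $d$, let $1,P,Q$ be linearly independent over $k$, and let $p>8d^4$. Then for all $f_0,f_1,f_2:k^2\to\mathbb C$,*

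$$|\Lambda(f_0,f_1,f_2)-\mathcal M(f_0,f_1,f_2)|\le Cd^{7/2}q^{-1/4}\,\|f_0\|_2\,\|f_1\|_{\rm row}\,\|f_2\|_{\rm col}.$$

If $P,Q\in\mathbb Q(t)$ and $1,P,Q$ are independent over $\mathbb Q$, the hypotheses hold modulo all but finitely many primes. So the main theorem of [Li] holds with $1/4$ in place of $1/40960$.

**Corollary 2.** *Under the same hypotheses, let $A\subset k^2$ have density $\delta>0$, and put $\mathcal M_A=\mathcal M(1_A,1_A,1_A)$. Then $\mathcal M_A\ge\delta^3$ and*

$$\Lambda(1_A,1_A,1_A)=\mathcal M_A\Big(1+O\big(d^{7/2}q^{-1/4}\delta^{-3/2}\big)\Big).$$

*If $\delta\ge C'd^{7/3}q^{-1/6}$, then at least $\delta^3q^3/2$ triples $(x,y,t)$ give a corner in $A$ with three distinct points. The implied constant and $C'$ are absolute.*

**Corollary 3.** *Under the same hypotheses, for all $g_0,g_1,g_2:k\to\mathbb C$,*

$$\Big|\frac1{q^2}\sum_{x,t}g_0(x)g_1(x+P(t))g_2(x+Q(t))-\prod_i\mathbb Eg_i\Big|\le Cd^{7/2}q^{-1/4}\prod_i\|g_i\|_2 .$$

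*Every subset of $k$ with at least $C'd^{7/3}q^{5/6}$ elements contains three distinct elements $x,x+P(t),x+Q(t)$.*

Corollary 3 extends Lewko's exponents from $(t,t^2)$ to all pairs $P,Q$. The next result limits further improvement of Theorem 1.

**Theorem 4.** *Let $P(t)=t$ and $Q(t)=t^2$.*

*(a) If $q=p^2$ with $p$ odd, there are $1$-bounded $f_i$ with $|\Lambda-\mathcal M|\ge(1-q^{-1})q^{-1/4}$.*

*(b) If $q=p$ is large, there are $1$-bounded $f_i$ with $|\Lambda-\mathcal M|\ge cp^{-1/3}$, where $c>0$ is absolute.*

Thus the exponent in Theorem 1 is optimal, even for bounded functions. If only prime fields are allowed, the best exponent valid for all $P,Q$ lies in $[1/4,1/3]$. We do not determine it, and we do not claim that the density exponent $1/6$ is optimal.

### Method

As in [BC, DLS, HLY], the problem reduces to bounding the operator norm of a $q\times q$ matrix of exponential sums, whose typical entry we normalise to have size $1$. One application of $TT^*$ gives the bound $q^{3/4}$, which leads to the exponent $1/8$. We need the optimal bound $q^{1/2}$. Lewko obtained it for the parabola by recognising a multiplicative convolution. He also remarked that iterating $TT^*$ would require square-root cancellation in singular sums in more and more variables.

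We obtain such cancellation without studying the geometry of those sums. By Deligne's theorem, the growth exponent of an exponential sum over the extensions of $k$ lies in $\frac12\mathbb Z$, so any upper bound for it can be rounded down. This principle is classical; see for example Hooley [Ho]. Applied to the entries of a fivefold matrix product, it improves $3/4$ to $7/10$. Applied inductively to all moments, it improves any exponent below $3/4$ to $1/2$. The final constant comes only from bounds for Betti numbers, so the geometric input can be qualitative.

## 2. Exponential sums

Fix a nontrivial additive character $\psi$ of $k$. Let $k_n$ be the extension of degree $n$, let $q_n=q^n$, and let $\psi_n=\psi\circ\mathrm{Tr}_{k_n/k}$.

**Convention.** In Sections 2–4, implied constants may depend on all the data, including $k$, but not on $n$ or on matrix indices.

A *system of size $(L,D)$* consists of a closed algebraic set $V\subset\mathbb A^M$ defined by $r$ polynomials, where $M+r\le L$, and a further polynomial $\phi$. All these polynomials have coefficients in $k$ and degree at most $D$, with $D\ge1$. Put

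$$\Sigma_n=\sum_{z\in V(k_n)}\psi_n(\phi(z)).$$

The *degree* of a nonconstant function $h$ on an irreducible curve $Y$ over $\bar k$ is $[\bar k(Y):\bar k(h)]$. It is the number of poles on the smooth projective model, counted with multiplicity, so it is subadditive. If it is less than $p$, then $dh\ne0$ and $h$ is not of the form $g^p-g$.

We use three standard results.

**(A)** There is an absolute constant $c_0\ge1$ such that, for every system of size $(L,D)$,

$$\Sigma_n=\sum_j m_j\omega_j^n\quad(n\ge1),\qquad \sum_j|m_j|\le(c_0D)^L .$$

Here the $m_j$ are nonzero integers, the $\omega_j$ are distinct complex numbers, and $|\omega_j|=q^{w_j/2}$ with $w_j\in\mathbb Z$. No smoothness is assumed. The formula is the Grothendieck trace formula, and the integrality of the $w_j$ is Deligne's theorem [De, §3.3]. The bound on the number of terms is due to Bombieri [Bo2]; see also Katz [Ka].

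**(B)** (Weil's bound; see [Bo1].) Suppose that $\dim V\le1$ and that $\phi$ is nonconstant of degree less than $p$ on every one-dimensional irreducible component of $V$ over $\bar k$. Then $\Sigma_n=O(q_n^{1/2})$. Also, a geometrically irreducible curve has $q_n+O(q_n^{1/2})$ points over $k_n$.

**(C)** (Bézout's inequality.) The number of irreducible components of an affine algebraic set is bounded in terms of the number of variables and the number and degrees of its equations.

**Lemma 5 (rounding).** *Consider a system of size $(L,D)$, and let $w\in\mathbb Z$. If $\Sigma_n=O(q_n^\theta)$ for some $\theta<(w+1)/2$, then*

$$|\Sigma_n|\le(c_0D)^Lq_n^{w/2}\qquad\text{for all }n\ge1 .$$

*Proof.* The series $\sum_{n\ge1}\Sigma_nz^n$ converges for $|z|<q^{-\theta}$. By (A) it represents $\sum_jm_j\omega_jz/(1-\omega_jz)$, which has a pole at every $\omega_j^{-1}$. Hence $|\omega_j|\le q^\theta$, and so $w_j\le w$ for all $j$. Now apply the triangle inequality in (A). ∎

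The implied constant in the hypothesis does not appear in the conclusion. In particular, the constant in the first assertion of (B) may be taken to be $(c_0D)^L$. The same holds for the second assertion. Indeed, the proof above, applied to $|V(k_n)|-q^n$, shows that $q$ occurs among the $\omega_j$ with coefficient $1$ and that the other $\omega_j$ have modulus at most $q^{1/2}$.

We will also apply these statements over the base field $k_n$, with character $\psi_n$.

## 3. Self-improving bounds for operator norms

Let $(V,\phi)$ be a system, and let $u,v$ be two more polynomials over $k$. Define matrices $N_n=N_n^V$ by

$$N_n(a,b)=\sum_{\substack{z\in V(k_n)\\u(z)=a,\ v(z)=b}}\psi_n(\phi(z)),\qquad a,b\in k_n. \tag{1}$$

We write $\|\cdot\|$ for the operator norm on $\ell^2$ and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm, both with counting measure.

**Proposition 6.** *Suppose that the entries of $N_n$ are $O(1)$. Suppose also that there is a constant $C_1$ such that, for all $n$, every row of $N_nN_n^*$ and of $N_n^*N_n$ has at most $C_1$ entries of modulus greater than $C_1q_n^{1/2}$. Then $\|N_n\|=O(q_n^{7/10})$.*

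*Proof.* Write $N=N_n$. Decompose $NN^*=E+R$, where $E$ consists of the entries of modulus greater than $C_1q_n^{1/2}$. The matrix $E$ is Hermitian, so it has $O(1)$ nonzero entries in each row and column. These entries are $O(q_n)$. The entries of $R$ are $O(q_n^{1/2})$, so its rows and columns have $\ell^2$ norm $O(q_n)$. Decompose $N^*N=E'+R'$ in the same way. Schur's test gives

$$\|N\|^2\le\|E\|+\|R\|=O(q_n^{3/2}).$$

Now consider

$$W_n=NN^*NN^*N=ENE'+ENR'+RNE'+RNR' .$$

The entries of $ENE'$ are $O(q_n^2)$, and those of $ENR'$ and $RNE'$ are $O(q_n^{5/2})$. An entry of $RNR'$ is a row of $R$ times $N$ times a column of $R'$, so it is $O(q_n\cdot q_n^{3/4}\cdot q_n)$. Hence

$$W_n(a,b)=O(q_n^{11/4})\qquad\text{for all $n$ and all }a,b\in k_n. \tag{2}$$

Fix $n$ and $a,b\in k_n$. Consider the subset of $V^5$ defined by

$$u(z_1)=a,\quad v(z_1)=v(z_2),\quad u(z_2)=u(z_3),\quad v(z_3)=v(z_4),\quad u(z_4)=u(z_5),\quad v(z_5)=b,$$

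with phase $\sum_{i=1}^5(-1)^{i+1}\phi(z_i)$. This is a system over $k_n$ whose size does not depend on $n,a,b$. Its exponential sum over $k_{nj}$ is $W_{nj}(a,b)$ for every $j\ge1$.

Since $11/4<3$, the bound (2) and Lemma 5 over $k_n$, with $w=5$, give $W_n(a,b)=O(q_n^{5/2})$ uniformly in $n,a,b$. The singular values of $W_n$ are the fifth powers of those of $N$. Therefore

$$\|N\|^5=\|W_n\|\le\|W_n\|_{\rm HS}=O(q_n^{7/2}).\qquad∎$$

**Proposition 7.** *Let $(V,\phi)$ have size $(L,D)$, and let $u,v$ have degree at most $D$. Suppose that $\|N_n\|_{\rm HS}=O(q_n)$ and that $\|N_n\|=O(q_n^\theta)$ for some $\theta<3/4$. Then*

$$\|N_1\|\le(c_0D)^{L+1}q^{1/2}.$$

*Proof.* Let $\tau_m(n)=\operatorname{tr}\big((N_nN_n^*)^m\big)$. This is the exponential sum over the $k_n$-points of

$$\big\{(z_j,z_j')_{j\in\mathbb Z/m}\in V^{2m}:\ v(z_j)=v(z'_j),\ u(z_j')=u(z_{j+1})\text{ for all }j\big\}$$

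with phase $\sum_j(\phi(z_j)-\phi(z'_j))$. That system has size $(2m(L+1),D)$. We claim that

$$\tau_m(n)\le(c_0D)^{2m(L+1)}q_n^{m+1}\qquad\text{for all }m,n\ge1. \tag{3}$$

For $m=1$ this follows from the Hilbert–Schmidt hypothesis and Lemma 5. If it holds for $m$, then

$$0\le\tau_{m+1}(n)\le\|N_n\|^2\tau_m(n)=O(q_n^{m+1+2\theta}).$$

Since $m+1+2\theta<m+5/2$, Lemma 5 with $w=2m+4$ gives (3) for $m+1$.

Taking $n=1$ in (3), we get

$$\|N_1\|\le\tau_m(1)^{1/(2m)}\le(c_0D)^{L+1}q^{1/2+1/(2m)}.$$

Let $m\to\infty$. ∎

## 4. The matrix attached to a corner

It costs nothing to let the parameter $t$ range over a curve. In this section and the next we assume the following.

**Setting.** $X\subset\mathbb A^M$ is a smooth, geometrically irreducible curve of genus $\gamma$, defined over $k$ by $r$ polynomials of degree at most $D$. The functions $P,Q$ on $X$ are given by polynomials over $k$ of degree at most $D$. In the function field of $X$, the elements $1,P,Q$ are linearly independent over $k$, hence over $\bar k$, and $P,Q$ have degree at most $d$. Finally, $p>8d^4+2\gamma$. We put

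$$L=M+r,\qquad B=(c_0D)^{L+1/2}.$$

Let $S=X\times X$. For a function $h$ on $X$, let $h_1,h_2$ be its pullbacks under the two projections. Given $(\xi,\eta)\in k^2$, put $\ell=\xi P+\eta Q$ and

$$u=P_2-P_1,\qquad v=Q_2-Q_1,\qquad\phi=\ell_1 .$$

Let $N^{\xi,\eta}$ be the matrix $N_1^S$ defined by (1).

**Theorem 8.** *If $(\xi,\eta)\ne(0,0)$, then $\|N^{\xi,\eta}\|\le B^2q^{1/2}$.*

*Proof.* All geometric statements are over $\bar k$. Note that $\ell$ is nonconstant of degree at most $2d<p$.

**Step 1: degrees on the level curves of $u$ and $v$.** Let $Y\subset S$ be an irreducible curve on which $u$ or $v$ is constant. We claim that on $Y$,

$$\phi\text{ is nonconstant, and }\phi,u,v\text{ have degree at most }2d^2. \tag{4}$$

Suppose that $u$ is constant; the other case is symmetric. Since $P_2-P_1$ is constant and $P$ has finite fibres, both projections $Y\to X$ are nonconstant. So $\bar k(Y)$ is generated by two copies $K_1,K_2$ of $\bar k(X)$. Each has degree at most $d$ over the common subfield $\bar k(P_1)=\bar k(P_2)$. Hence $[\bar k(Y):K_i]\le d$. Pullback to $Y$ thus multiplies degrees by at most $d$, and (4) follows.

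**Step 2: the fibres of $(u,v)$ over points $(a,b)\ne(0,0)$ have $O(1)$ elements.** By (C) it suffices to show that they are finite. Let $\mathcal C$ be the closure of the image of $(P,Q):X\to\mathbb A^2$. It is an irreducible curve, and the image omits only finitely many of its points.

If the fibre over $(a,b)$ were infinite, then $\mathcal C$ and $\mathcal C+(a,b)$ would share infinitely many points, and so would be equal. For some $c\in\mathcal C$, all $p$ points $c+j(a,b)$ with $j\in\mathbb F_p$ would then lie in the image. So $bP-aQ$ would take the same value at $p$ points of $X$. This is impossible, because $bP-aQ$ is nonconstant of degree at most $2d<p$.

**Step 3: the mixed derivative $\partial_u\partial_v\phi$ is nonzero.** Let $s=dQ/dP$. If $s$ were a constant $\lambda$, then $d(Q-\lambda P)=0$, although $Q-\lambda P$ is nonconstant of degree less than $p$. So $s$ is nonconstant.

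Each of $dP,dQ$ has at most $2d$ poles, and hence at most $2d+2\gamma-2$ zeros, counted with multiplicity. Thus $\deg s\le4d+2\gamma-2<p$. At any zero of $s$ on the projective model of $X$, the form $ds/s$ therefore has nonzero residue. The exact form $d\ell\ne0$ has no residues. It follows that the function $\sigma$ defined by

$$ds/s=\sigma\,d\ell$$

is nonconstant. (A similar use of simple poles appears in [Li, §4, Step 3].)

Put $m=\xi+\eta s=d\ell/dP\ne0$, so that $ds=\sigma m\,dQ$. On $S$ we have $du=dP_2-dP_1$ and $dv=s_2\,dP_2-s_1\,dP_1$. Hence

$$du\wedge dv=(s_1-s_2)\,dP_1\wedge dP_2\ne0 .$$

Since $dv-s_2\,du=(s_2-s_1)\,dP_1$ and $d\phi=m_1\,dP_1$, we have

$$d\phi=\alpha\,du+\beta\,dv,\qquad\beta=\frac{m_1}{s_2-s_1},\quad\alpha=-s_2\beta. \tag{5}$$

Differentiating $\beta$ gives

$$d\beta=\frac{m_2\,ds_1-m_1\,ds_2}{(s_2-s_1)^2}=\frac{m_1m_2}{(s_2-s_1)^2}\,(\sigma_1\,dQ_1-\sigma_2\,dQ_2).$$

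Together with $d(d\phi)=0$, this yields

$$-d\alpha\wedge du=d\beta\wedge dv=\frac{m_1m_2(\sigma_1-\sigma_2)}{(s_2-s_1)^2}\,dQ_1\wedge dQ_2 ,$$

which is nonzero because $\sigma$ is nonconstant.

Choose a nonempty principal open set $U\subset S$, defined over $k$, on which $\alpha,\beta$ are regular and neither $du\wedge dv$ nor $d\beta\wedge dv$ vanishes. The three maps

$$(u,v),\quad(v,\beta),\quad(u,\alpha):\ U\to\mathbb A^2$$

are then étale. In particular, their fibres are finite, and have $O(1)$ elements by (C). By adding one coordinate we regard $U$ as a closed algebraic set.

**Step 4: the matrices $N_n^U$ satisfy the hypotheses of Proposition 6.** Their entries are $O(1)$ by Step 3. The $(a,a')$ entry of $N_n^U(N_n^U)^*$ is the exponential sum over the $k_n$-points of

$$\Gamma_{a,a'}=\{(z,z')\in U^2:\ u(z)=a,\ u(z')=a',\ v(z)=v(z')\}$$

with phase $\Phi=\phi(z)-\phi(z')$. The map $v:\Gamma_{a,a'}\to\mathbb A^1$ is a fibre product of étale maps, so it is étale. Thus every irreducible component $\Gamma$ of $\Gamma_{a,a'}$ is a smooth curve on which $dv\neq0$.

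Fix $a$. Call $a'$ *bad* if $\Phi$ is constant on some such component $\Gamma$. By (5), $d\Phi=(\beta(z)-\beta(z'))\,dv$ on $\Gamma$. So in that case $\Gamma$ lies in

$$Z_a=\{(z,z')\in U^2:\ u(z)=a,\ v(z)=v(z'),\ \beta(z)=\beta(z')\}.$$

Since $(v,\beta)$ has finite fibres, $\dim Z_a\le1$. Hence $\Gamma$ is an irreducible component of $Z_a$. Different bad values $a'$ give different components. By (C), there are only $O(1)$ bad values, uniformly in $a$.

Now suppose that $a'$ is not bad, and let $\Gamma$ be a component of $\Gamma_{a,a'}$. Let $Y,Y'\subset S$ be the closures of its two projections. These are curves on which $u$ is constant and $v$ is nonconstant. The field $\bar k(\Gamma)$ is generated by $\bar k(Y)$ and $\bar k(Y')$. By (4), each of these has degree at most $2d^2$ over $\bar k(v)$, so $\bar k(\Gamma)$ has degree at most $2d^2$ over each of them. Using (4) again, on $\Gamma$ we have

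$$\deg\Phi\le2\cdot2d^2\cdot2d^2=8d^4<p .$$

Thus (B) applies to the system $(\Gamma_{a,a'},\Phi)$ over $k_n$. Its size does not depend on $n,a,a'$. By Lemma 5, the entry is $O(q_n^{1/2})$ uniformly.

This proves the hypothesis on $N_n^U(N_n^U)^*$. For $(N_n^U)^*N_n^U$, exchange $u$ with $v$ and $\alpha$ with $\beta$. Proposition 6 now gives $\|N_n^U\|=O(q_n^{7/10})$.

**Step 5: conclusion.** The set $S\setminus U$ has dimension at most one, so it has $O(q_n)$ points over $k_n$. Hence $N_n^S-N_n^U$ has $O(q_n)$ nonzero entries. By Step 2 they are all $O(1)$, except possibly the entry at $(0,0)$. By (4) and (B), applied to $\{u=v=0\}\subset S$, we have $N_n^S(0,0)=O(q_n^{1/2})$. Therefore

$$\|N_n^S-N_n^U\|_{\rm HS}=O(q_n^{1/2}).$$

It follows that $\|N_n^S\|=O(q_n^{7/10})$ and $\|N_n^S\|_{\rm HS}=O(q_n)$. The system $(S,\phi)$ has size $(2L,D)$, so Proposition 7 gives

$$\|N_1^S\|\le(c_0D)^{2L+1}q^{1/2}=B^2q^{1/2}.\qquad∎$$

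## 5. Proof of Theorem 1 and its corollaries

For $f,g:k^2\to\mathbb C$, define

$$T(f,g)(x,y)=\frac1q\sum_{t\in X(k)}f(x+P(t),y)\,g(x,y+Q(t)).$$

Put $f^{\rm r}(y)=\mathbb E_af(a,y)$ and $g^{\rm c}(x)=\mathbb E_bg(x,b)$, and regard both as functions on $k^2$.

**Theorem 9.** *In the setting of Section 4,*

$$\|T(f,g)-f^{\rm r}g^{\rm c}\|_2\le3Bq^{-1/4}\|f\|_{\rm row}\|g\|_{\rm col}.$$

Besides rational functions, this covers corners whose pair of side lengths lies on an elliptic curve, for example.

*Proof.* The argument is a version of the reduction in [HLY, LSTW]. Let $\widehat f(\xi,\eta)=\mathbb E_{x,y}f(x,y)\psi(-\xi x-\eta y)$, and let

$$K(\xi,\eta)=\frac1q\sum_{t\in X(k)}\psi(\xi P(t)+\eta Q(t)).$$

By (B) and the remark after Lemma 5,

$$|K(\xi,\eta)-1_{\xi=\eta=0}|\le Bq^{-1/2}. \tag{6}$$

First consider the contribution of $f^{\rm r}$. We have $T(f^{\rm r},g)-f^{\rm r}g^{\rm c}=f^{\rm r}h$, where

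$$\widehat h(\xi,\eta)=\widehat g(\xi,\eta)\big(K(0,\eta)-1_{\eta=0}\big).$$

By (6), $\|h\|_2\le Bq^{-1/2}\|g\|_2$. Also $\|f^{\rm r}\|_\infty^4\le q\,\mathbb E_y|f^{\rm r}(y)|^4\le q\|f\|_{\rm row}^4$. Hence

$$\|T(f^{\rm r},g)-f^{\rm r}g^{\rm c}\|_2\le Bq^{-1/4}\|f\|_{\rm row}\|g\|_{\rm col}.$$

Since $\|f-f^{\rm r}\|_{\rm row}\le\|f\|_{\rm row}$ and $1+\sqrt2<3$, it remains to show that

$$\|T(f,g)\|_2^2\le2B^2q^{-1/2}\|f\|_{\rm row}^2\|g\|_{\rm col}^2\qquad\text{when }f^{\rm r}=0. \tag{7}$$

Put $F_a(x,y)=f(x,y)\overline{f(x+a,y)}$ and $G_b(x,y)=g(x,y)\overline{g(x,y+b)}$. Then

$$\sum_a\|F_a\|_2^2=q\|f\|_{\rm row}^4,\qquad\sum_b\|G_b\|_2^2=q\|g\|_{\rm col}^4. \tag{8}$$

Expand the square, writing $u=P(t_2)-P(t_1)$ and $v=Q(t_2)-Q(t_1)$. Fourier inversion gives

$$\begin{aligned}\|T(f,g)\|_2^2&=q^{-2}\sum_{t_1,t_2}\mathbb E_{x,y}\,F_u(x+P(t_1),y)\,G_v(x,y+Q(t_1))\\&=q^{-2}\sum_{\xi,\eta}\sum_{a,b}\widehat{F_a}(\xi,\eta)\,N^{\xi,-\eta}(a,b)\,\widehat{G_b}(-\xi,-\eta).\end{aligned}$$

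By Theorem 8, Cauchy–Schwarz in $(\xi,\eta)$, Parseval and (8), the terms with $(\xi,\eta)\ne(0,0)$ contribute at most

$$q^{-2}B^2q^{1/2}\Big(\sum_a\|F_a\|_2^2\Big)^{1/2}\Big(\sum_b\|G_b\|_2^2\Big)^{1/2}=B^2q^{-1/2}\|f\|_{\rm row}^2\|g\|_{\rm col}^2 .$$

For the remaining term we use

$$\widehat{F_a}(0,0)=\sum_{\xi,\eta}|\widehat f(\xi,\eta)|^2\psi(-\xi a),\qquad\widehat{G_b}(0,0)=\sum_{\xi',\eta'}|\widehat g(\xi',\eta')|^2\psi(-\eta'b).$$

These identities show that the term equals

$$\sum_{\xi,\eta,\xi',\eta'}|\widehat f(\xi,\eta)|^2\,|\widehat g(\xi',\eta')|^2\,|K(\xi,\eta')|^2 .$$

As $f^{\rm r}=0$, only $\xi\neq0$ contributes. By (6) the sum is at most $B^2q^{-1}\|f\|_2^2\|g\|_2^2$. This proves (7). ∎

*Proof of Theorem 1.* Let $\Delta(t)$ be the product of the denominators of $P$ and $Q$, and take

$$X=\{(t,w)\in\mathbb A^2:\ w\Delta(t)=1\}.$$

This is the affine line with the poles removed. We may take $\gamma=0$, $L=3$ and $D=2d+1$, so $B=(c_0(2d+1))^{7/2}$. Finally,

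$$\Lambda-\mathcal M=\mathbb E\big[f_0\,(T(f_1,f_2)-f_1^{\rm r}f_2^{\rm c})\big],$$

and the result follows from Cauchy–Schwarz and Theorem 9. ∎

*Proof of Corollary 2.* Let $\rho(y)=\mathbb E_x1_A(x,y)$ and $\kappa(x)=\mathbb E_y1_A(x,y)$, so that $\mathcal M_A=\mathbb E[1_A\rho\kappa]$. The quotients below are taken to be zero outside $A$. Hölder's inequality gives

$$\delta^3\le\mathbb E[1_A\rho\kappa]\ \mathbb E[1_A/\rho]\ \mathbb E[1_A/\kappa]\le\mathcal M_A .$$

Apply Theorem 1 to

$$f_0=1_A\sqrt{\rho\kappa},\qquad f_1=1_A/\sqrt\rho,\qquad f_2=1_A/\sqrt\kappa .$$

The first two points of a corner share a row, and the first and third share a column. So the weights cancel, both in $\Lambda$ and in $\mathcal M$. Moreover $\|f_0\|_2^2=\mathcal M_A$, $\|f_1\|_{\rm row}\le1$ and $\|f_2\|_{\rm col}\le1$. Therefore

$$|\Lambda(1_A,1_A,1_A)-\mathcal M_A|\le Cd^{7/2}q^{-1/4}\mathcal M_A^{1/2}\le Cd^{7/2}q^{-1/4}\delta^{-3/2}\mathcal M_A .$$

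If $\delta\ge C'd^{7/3}q^{-1/6}$ with $C'$ large, this gives $\Lambda\ge3\delta^3/4$. At most $2d$ values of $t$ satisfy $P(t)Q(t)=0$. They contribute at most $2d\delta/q\le\delta^3/4$ to $\Lambda$. ∎

*Proof of Corollary 3.* Apply Theorem 1 to $f_i(x,y)=g_i(x+y)$. Each of the three norms of $f_i$ equals $\|g_i\|_2$, which gives the inequality.

For the indicator function of a set of density $\delta$, the main term is $\delta^3$ and the error is at most $Cd^{7/2}q^{-1/4}\delta^{3/2}$. The zeros of $PQ(P-Q)$ contribute at most $4d\delta/q$. The main term exceeds the sum of these two quantities once $\delta\ge C'd^{7/3}q^{-1/6}$. ∎

## 6. Proof of Theorem 4

Let $P=t$ and $Q=t^2$. Write $e_p(z)=e^{2\pi iz/p}$, and take $\psi=e_p\circ\mathrm{Tr}$, where $\mathrm{Tr}$ is the trace to $\mathbb F_p$. In this section all implied constants are absolute.

Given a $1$-bounded $f:k\to\mathbb C$ and any map $b:k\to k^\times$, put $f_1(x,y)=f(x)$ and $f_2(x,y)=\psi(b(x)y)$. Then $\mathcal M=0$. For a suitable $f_0$ of modulus one,

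$$\Lambda(f_0,f_1,f_2)=\mathbb E_x\big|\mathbb E_t\,f(x+t)\psi(b(x)t^2)\big|. \tag{9}$$

It remains to choose $f$ and $b$.

### Part (a)

Let $q=p^2$. Put $f(x)=e_p(x^{p+1})$, $b(0)=1$, and $b(x)=x^p/(2x)$ for $x\ne0$. Fix $x\neq0$, and write $\nu=x^{p+1}\in\mathbb F_p^\times$ and $w=\mathrm{Tr}(x^pt)$. Then

$$(x+t)^{p+1}=\nu+w+t^{p+1},\qquad\frac{w^2}{2\nu}=t^{p+1}+\mathrm{Tr}(b(x)t^2).$$

Hence

$$f(x+t)\psi(b(x)t^2)=e_p\big(\nu+w+w^2/(2\nu)\big).$$

As $t$ ranges over $k$, the value $w$ is uniformly distributed in $\mathbb F_p$. So the inner average in (9) is a normalised Gauss sum, of modulus $p^{-1/2}=q^{-1/4}$. This holds for every $x\ne0$, which proves (a).

### Part (b)

Let $q=p$ be large, and put $Z=\sqrt p$. Fix a smooth function $W:\mathbb R\to[0,1]$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $\tau,\xi\in\mathbb F_p$ put

$$G(\tau,\xi)=\sum_{n\in\mathbb Z}W(n/Z)\,e_p(\tau n^2+\xi n).$$

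**Step 1: estimates for $G$.** Let $j_\tau(h)$ be the residue of $2\tau h$ modulo $p$ of least absolute value. Then

$$|G(\tau,\xi)|^2=\sum_{|h|\le4Z}e_p(\tau h^2+\xi h)A_\tau(h),\qquad A_\tau(h)=\sum_nW\Big(\frac nZ\Big)W\Big(\frac{n+h}Z\Big)e_p(j_\tau(h)n).$$

The trivial bound and two summations by parts give

$$|A_\tau(h)|\ll Z\,(1+|j_\tau(h)|/Z)^{-2}.$$

If $|h|,|j_\tau(h)|\le Z/20$, then every nonzero summand has argument in $[-\pi/5,\pi/5]$, and so $|A_\tau(h)|\gg Z$.

The lattice $\mathcal L_\tau=\{(h,j)\in\mathbb Z^2:j\equiv2\tau h \pmod p\}$ has covolume $p=Z^2$. Let $\lambda(\tau)$ be the least sup-norm of a nonzero vector in it. By Minkowski's theorem, $\lambda(\tau)\le Z$. The lattice lies on parallel lines spaced $\gg p/\lambda(\tau)\ge Z$ apart, and its points on each line are spaced at least $\lambda(\tau)$ apart. So any square of side $8Z$ contains $O(Z/\lambda(\tau))$ lattice points. Covering the strip $|h|\le4Z$ by such squares and summing the bound for $A_\tau$, we obtain

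$$|G(\tau,\xi)|^2\ll p/\lambda(\tau). \tag{10}$$

Parseval's identity gives

$$\mathbb E_\xi|G(\tau,\xi)|^2\ll p^{1/2},\qquad\mathbb E_\xi|G(\tau,\xi)|^4=\sum_h|A_\tau(h)|^2. \tag{11}$$

**Step 2: many large values of $G$.** Let $H=p^{1/6}$. There are $\gg p^{1/3}$ pairs of coprime integers $h_0,j_0\in[H,2H]$. For each pair define $\tau$ by $2\tau h_0\equiv j_0\pmod p$.

Suppose $(h,j)\in\mathcal L_\tau$ has sup-norm at most $2H$. Then $h_0j-j_0h$ is divisible by $p$ and has modulus at most $8H^2<p$. So $(h,j)$ is an integer multiple of $(h_0,j_0)$. Consequently $H\le\lambda(\tau)\le2H$, and different pairs give different values of $\tau$.

Each multiple $m(h_0,j_0)$ with $|m|\le Z/(40H)$ contributes $\gg p$ to the last sum in (11). Hence

$$\mathbb E_\xi|G(\tau,\xi)|^4\gg p^{4/3}.$$

By (11), the $\xi$ with $|G(\tau,\xi)|^2\le\varepsilon p^{5/6}$ contribute $O(\varepsilon p^{4/3})$ to this moment. By (10), $|G(\tau,\xi)|^4\ll p^{5/3}$ for all $\xi$. Taking $\varepsilon$ to be a small constant, we find $\gg p^{2/3}$ values of $\xi$ with

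$$|G(\tau,\xi)|\gg p^{5/12}. \tag{12}$$

In total, (12) holds for $\gg p$ pairs $(\tau,\xi)$, all with $\lambda(\tau)\le2H$.

**Step 3: a bounded function with many quadratic correlations.** Each $\tau$ with $\lambda(\tau)\le Z/4$ is determined by a vector $(h,j)$ with $1\le h\le Z/4$ and $|j|\le Z/4$. There are fewer than $p$ such vectors, so some $\tau_0$ has $\lambda(\tau_0)>Z/4$. It differs from every $\tau$ used in Step 2. By (10), the function

$$\vartheta(z)=c_1p^{-1/4}G(\tau_0,z)$$

is $1$-bounded for a small absolute constant $c_1>0$.

For $\mu\ne0$, completing the square gives

$$\big|\mathbb E_z\vartheta(z)e_p(\mu z^2+\nu z)\big|=c_1p^{-3/4}\Big|G\Big(\tau_0-\frac1{4\mu},-\frac\nu{2\mu}\Big)\Big| .$$

Every pair $(\tau,\xi)$ with $\tau\ne\tau_0$ occurs exactly once on the right. By (12), there is a set $E\subset\mathbb F_p^2$ with $p\ll|E|\le p$ such that

$$\big|\mathbb E_z\vartheta(z)e_p(\mu z^2+\nu z)\big|\gg p^{-1/3}\qquad\text{for all }(\mu,\nu)\in E. \tag{13}$$

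**Step 4: choice of $f$ and $b$.** Choose $(\mu_0,\nu_0)\in\mathbb F_p^2$ uniformly at random. The expected number of ordered pairs of distinct points of $E$ collinear with it is at most $|E|^2/p\le|E|$. The expected number of points of $E$ with $\mu=\mu_0$ is at most $1$. By Markov's inequality, we may fix $(\mu_0,\nu_0)$ so that these numbers are at most $3|E|$ and $3$.

By Cauchy–Schwarz, the expression

$$x=-\frac{\nu-\nu_0}{2(\mu-\mu_0)},\qquad(\mu,\nu)\in E,\ \mu\ne\mu_0,$$

takes at least $(|E|-3)^2/(4|E|)\gg p$ values. For each such $x$ choose a corresponding $(\mu,\nu)$ and put $b(x)=\mu-\mu_0$. For all other $x$ put $b(x)=1$. Finally, let

$$f(z)=\vartheta(z)e_p(\mu_0z^2+\nu_0z).$$

For each of these $\gg p$ values of $x$, the substitution $z=x+t$ and (13) give

$$\big|\mathbb E_tf(x+t)e_p(b(x)t^2)\big|=\big|\mathbb E_z\vartheta(z)e_p(\mu z^2+\nu z)\big|\gg p^{-1/3}.$$

Part (b) now follows from (9). ∎
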